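\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\IR{{\mathbb R}}
\def\Tor{\text{\rm Tor}}
\def\pQ{{\partial Q}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cR{\mathcal{R}}
\def\sA{\mathsf{A}}
\def\sC{\mathsf{C}}
\def\sP{\mathsf{P}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\dist{\operatorname{dist}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Ergodicity of semi-dispersing billiards\\ without cylindrical walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Local Ergodic Theorem leads to the ergodicity of a semi-dispersing
billiard only after three facts have been checked: almost every
trajectory is sufficient, the Chernov--Sinai Ansatz holds, and the
non-sufficient trajectories do not separate the phase space. We
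dispense with all three for a large class of tables in every
dimension. A semi-dispersing billiard with analytic walls and
nondegenerate corners is ergodic and completely hyperbolic whenever it
has a curved wall and none of its curved walls is a cylinder. The flat
walls are arbitrary, and the curved walls may have zero Gaussian
curvature everywhere.
\end{abstract}

\section{Introduction}

The ergodic theory of semi-dispersing billiards grew out of the
Boltzmann--Sinai hypothesis on gases of hard balls. Since \cite{Si70}
its proofs have had a local part and a global part. The local part is
the Local Ergodic Theorem \cite{SC87,KSS90,BCST}: a sufficient (that
is, hyperbolic) point has a neighborhood inside one ergodic component.
It requires the Ansatz, which says that almost every singular
trajectory is sufficient. The global part consists in showing that the
non-sufficient points have measure zero and do not disconnect the
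phase space. Sim\'anyi completed this program for hard balls on a
torus \cite{Sim09,Sim13}, using the special structure of that model.

For general tables much less is known. Chernov and Sim\'anyi \cite{CS}
removed the Ansatz from the planar Local Ergodic Theorem; see
\cite{Sim10} for a proposed extension to higher dimensions. They noted
that the global part remained open even in the plane, since it contains
the problem of whether almost every trajectory in a polygon is dense.
Polygons with a pocket at each vertex had been treated in \cite{CT}. In
higher dimensions there is a further difficulty. A curved wall may be
flat in some directions, as a cone is. A trajectory can then hit curved
walls many times and still be non-sufficient.

Zero curvature has recently yielded to a different method. Building on
\cite{GK,FM}, OpenAI \cite{OA} proved ergodicity for all irrational
triangles. Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW} proved it
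for geodesic flows on nonpositively curved surfaces of negative Euler
characteristic, and announced an extension to higher dimensions. For
analytic metrics see also \cite{LL}. These works concern either flat
walls or flows without singularities.

Here we treat flat, partially flat and strictly convex walls together,
in any dimension. We show that for analytic tables with a curved wall,
\emph{cylinders are the only possible obstruction to ergodicity}. The
main step is a local ergodic theorem valid at every collision with a
curved wall, \emph{whether or not the trajectory is sufficient}. We
prove it by induction on the dimension of the neutral space. At the
bottom level we use stable and unstable manifolds. At the higher levels
we use wave fronts that are followed only until the neutral space
shrinks, where the inductive hypothesis takes over. A rigidity lemma
shows that this happens soon enough unless some wall is a cylinder.

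Several ingredients have clear predecessors. The rigidity lemma is a
billiard relative of the rank rigidity theorem \cite{Ba,BS}. Our tail
bound uses the idea of \cite{CS} that only singularities actually
reached by a wave front need be counted. Crossing future singularities
along unstable directions is Sinai's device \cite{Si70}. Exceptional
hypersurfaces were removed, for hard balls and by another argument, in
\cite{Sim09,Sim13}. The last step, which handles the flat walls, adapts
the energy estimate and the long-segment cutoff of \cite{OA}.

We do not treat cylindrical walls. Thus our theorem does not contain
gases of three or more balls, nor the conjecture of Sim\'anyi and
Sz\'asz on cylindric billiards \cite{SS00}. It settles the
complementary class of analytic tables.

\section{Statement of the result}

Let $Q$ be a compact semi-analytic subset of $\IR^d$ or $\Tor^d$,
$d\ge2$, which is the closure of a connected open set. We suppose that
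$$
 \pQ=\Gamma\cup W_1\cup\dots\cup W_{m_0},
$$
where $\Gamma$ is a compact semi-analytic set of dimension at most
$d-2$ and the \emph{walls} $W_i$ are the components of
$\pQ\setminus\Gamma$. Each wall is an open subset of a connected
analytic hypersurface $\Sigma_i$ that contains its closure, and $Q$
lies on one side of it. Let $n$ be the inward unit normal and $K=dn$.
The table is \emph{semi-dispersing} if $K\ge0$ on every wall. After
enlarging $\Gamma$ we may and do assume that $K$ has constant rank on
each wall.

A wall is \emph{flat} if $K=0$ and \emph{curved} otherwise. A curved
wall is \emph{cylindrical} if some fixed nonzero vector is tangent to
it at every point, that is, if its normals do not span $\IR^d$.

Put $\ell(q)=\min\{1,\dist(q,\Gamma)\}$. We say that the corners are
\emph{nondegenerate} if the following two conditions hold.

\medskip\noindent
(C1) There are no cusps: for some $c_0>0$ and every $q\in Q$, the ball
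of radius $c_0\ell(q)$ about $q$ either misses $\pQ$, or meets it
exactly in its intersection with a single $\Sigma_i$.

\smallskip\noindent
(C2) The number of collisions per unit time is bounded.

\medskip\noindent
Condition (C2) is automatic for the usual transversal corners
\cite{BFK}.

The billiard flow $\Phi^t$ acts on $\Omega=Q\times S^{d-1}$ and
preserves the uniform measure $\mu$. We write $\nu$ for the induced
invariant measure on any cross-section. A trajectory is
\emph{singular} if it hits $\Gamma$ or is tangent to a wall, and
\emph{regular} otherwise.

\begin{theorem}\label{TmMain}
Let $Q$ be an analytic semi-dispersing table with nondegenerate
corners. Suppose that $Q$ has a curved wall and has no cylindrical
wall. Then the billiard flow is ergodic, and almost everywhere all its
Lyapunov exponents transversal to the flow are nonzero.
\end{theorem}

No assumption is made on the horizon or on the angles between the
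walls. We list three special cases.

\begin{corollary}
{\rm(a)} A planar semi-dispersing table with analytic sides and no
cusps is ergodic and completely hyperbolic, unless it is a polygon.

{\rm(b)} The same conclusion holds for a torus or a convex polyhedron
of any dimension, from whose interior finitely many disjoint convex
bodies with piecewise analytic boundaries have been removed, provided
that some face is curved and no face is cylindrical. Smooth analytic
bodies and truncated circular cones are examples.

{\rm(c)} In every polygon and every convex polyhedron, almost every
trajectory is dense in the table.
\end{corollary}

For (a), note that a planar curved wall cannot be cylindrical. For
(c), remove a small ball. The trajectories that never meet it form an
invariant set of the new billiard, which is null by the theorem.

\section{Proof of the result}

Throughout, $f$ is the indicator of an invariant set. Statements about
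$f$ are understood modulo null sets. We use the standard stratification
and volume properties of subanalytic sets \cite{BM}. A closed set is
\emph{thin} if it is locally subanalytic of positive codimension.

\subsection{Neutral vectors}

A \emph{segment} is a finite string of consecutive collisions together
with the adjacent straight links. The regular segments with a given
sequence of walls (lifted to $\IR^d$ in the case of a torus) form an
analytic manifold of dimension $2d-2$ carrying the measure $\nu$. We
call its components \emph{cells}. There are countably many cells.

A variation of a trajectory is described by a Jacobi field $J\perp v$.
We identify the spaces $v^\perp$ on consecutive links by the
reflections. Then $J''=0$ on the links. At a collision $J$ is
continuous and $J'$ jumps by $BJ$, where
$$
 \la BJ,J\ra=2|\la v,n\ra|\,\la K\hat J,\hat J\ra\ge0
$$
and $\hat J$ is the projection of $J$ to the wall along $v$. Thus
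$\ker B=v^\perp\cap(\ker K+\IR v)$. The function $|J|^2$ is convex. The
increment of its derivative over a time interval is twice the
\emph{energy} $\int|J'|^2dt+\sum\la BJ,J\ra$. Hence, if $|J|$ does not
increase up to time $t_2$, then
\beq\label{energy}
 \text{energy on }[t_1,t_2]\le
 \frac{|J(t_1-h)|^2-|J(t_1)|^2}{2h}\qquad(h>0).
\eeq

The fields of zero energy on a segment are the constant fields with
values in the \emph{neutral space} $N=\bigcap\ker B$. The segment is
sufficient if $N=0$. The \emph{nullity} of a cell, and of every segment
in it, is the minimum of $\dim N$ over the cell. It is attained off a
thin set, and it does not increase when a segment is extended.

\begin{lemma}\label{LmShift}
Let $e\in N$. Shifting all links by $se$ produces a trajectory with the
same velocities and the same neutral space, as long as it stays
regular.
\end{lemma}

\noindent\emph{Proof}. Since $K$ has constant rank, each wall is
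foliated by pieces of affine subspaces tangent to $\ker K$, along which
$n$ and $\ker K$ are constant \cite{CL}. Every collision point moves
within such a piece. \qed

\medskip
The next lemma is the first of two places where we use the absence of
cylinders.

\begin{lemma}[Rigidity]\label{LmRigid}
Consider a cell of nullity $k\ge1$ with a curved collision. Outside a
thin set, each of its points has a neighborhood $\mathcal V$ and a
number $M$ such that no regular segment of nullity $k$ contains more
than $M$ subsegments belonging to $\mathcal V$.
\end{lemma}

\noindent\emph{Proof}. We work near a point where $\dim N=k$. A longer
segment of nullity $k$ has the same neutral space, and so do all nearby
segments. Hence $F=N\oplus\IR v$ is an analytic field of subspaces near
the whole longer segment.

Fix $w\in N$ and extend it to a local section of $F$. Differentiate
this section along a variation $J$ and project the result to $F^\perp$.
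We obtain $\sC J+\sP J'$, where $\sC(t)$ and $\sP(t)$ are operators on
$v^\perp$ with values in $F^\perp$, depending linearly on $w$. Since
$F$ is constant along a link, there
$$
 \sC'=0,\qquad \sP'=-\sC .
$$

At a collision write $w=w_0+\alpha v$ with $w_0\in\ker K$. The vector
$w_0$ is orthogonal to $n$ and to every variation of $n$. So the
variation of the reflection acts on $w$ as it does on $\alpha v$, and
$\sC J+\sP J'$ jumps by $\alpha BJ$. Thus $\sP$ is continuous, and
$\sC$ jumps by $(\alpha-\sP)B$.

Next vary $v$, keeping the collision point fixed. The inclusion
$F\subset\ker K+\IR v$ persists. Differentiating it gives
$B(\sP-\alpha)=0$, hence $\sP^TB=\alpha B$. Put $\sA=\sP-\sP^T$. We
conclude that $\sC$ jumps by $-\sA B$. Therefore
\beq\label{Aeq}
 \sA''=0\ \text{ on links},\qquad
 \sA'\ \text{ jumps by }\ \sA B+B\sA .
\eeq
Because $\la\sA,\sA B+B\sA\ra=2\operatorname{tr}(\sA^T\sA B)\ge0$, the
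function $a(t)=\sum_w|\sA|^2$ is convex. Here $w$ runs over an
orthonormal basis of $N$.

Evaluate all these operators just before a fixed curved collision of
the cell. We claim that $\sC$ cannot vanish for all $w$ on an open set.
Otherwise $F$ would be locally independent of $q$. For fixed $v$, some
fixed $w\ne0$, $w\perp v$, would then satisfy
$w-\alpha(y)v\in\ker K(y)$ on an open piece of the wall.
Differentiating $\la n(y),w-\alpha(y)v\ra=0$ gives $d\alpha=0$. So a
fixed nonzero vector would be tangent to that piece, and by analyticity
the wall would be cylindrical. Consequently, off a thin set, one of two
cases occurs.

\textbf{Case 1}: $(\sA,\sA')\ne0$ for some $w$. Then $a'$ strictly
increases over the segment. Indeed, otherwise $\sA$ is constant and
$\sA B=0$ at each collision, so $\sA$ vanishes on $N^\perp$. Being
antisymmetric and having no $N\times N$ block, it is then zero. By
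continuity, on each subsegment belonging to a small $\mathcal V$ the
function $a$ is bounded and $a'$ increases by a fixed amount. A
nonnegative convex function can do this only a bounded number of times
on disjoint intervals of fixed length.

\textbf{Case 2}: $(\sA,\sA')$ vanishes near our point for all $w$, and
$\sC\ne0$ for some $w$. By \eqref{Aeq}, $\sA=0$ along the entire longer
segment. So $\sC$ is constant and $\sP(t)=\sP(0)-t\sC$. But
$\sum_w|\sP|^2$ is bounded on $\mathcal V$. Hence all the subsegments
belonging to $\mathcal V$ lie within a bounded time of one another.
\qed

\subsection{Singularities and the tail bound}

Given a point in free flight, place two parallel discs across its
trajectory, close to each other. Let $U$ be the set of oriented lines
that cross both discs in the given direction. A passage through both
discs is a \emph{visit} to $U$. By shrinking the discs we can make $U$
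arbitrarily small. In this subsection and the next we regard the discs
as transparent walls and their rims as a part of $\Gamma$. This does
not affect nullities, and all members of a cell now make the same
visits.

On $U$ we use coordinates $(y,p)$, where $y$ lies in the first disc and
$p$ is the component of $v$ parallel to it. Then $d\nu=dy\,dp$.
Directions with $dp=0$ are called \emph{horizontal}. Let $\cS^+$ and
$\cS^-$ be the sets of points of $U$ with singular future and singular
past, respectively. \emph{Area} means $(2d-3)$-dimensional Hausdorff
measure.

\begin{lemma}\label{LmConormal}
Up to a set of zero area, $\cS^\pm$ is a countable union of analytic
hypersurfaces. Their conormals $\xi\,dy+\zeta\,dp$ satisfy
$\xi=\pm\cU\zeta$ for some positive definite matrix $\cU$. In
particular $\pm\la\xi,\zeta\ra>0$ on $\cS^\pm$, and $\cS^+\cap\cS^-$
has zero area.
\end{lemma}

\noindent\emph{Proof}. Call a ray singular if it ends on $\Gamma$ or
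touches a wall. The singular rays form a subanalytic set $S$ of
dimension at most $2d-3$. The tangent hyperplanes of its smooth part
have the form $\la n_*,J\ra=0$, where $J$ is evaluated at the singular
point and $n_*\perp v$ is a unit vector. So they contain all fields
that vanish at that point. Pulled back to $U$, these fields form a
graph $dp=-\cU\,dy$ with $\cU>0$. This proves the claim for $\cS^+$,
and time reversal gives it for $\cS^-$. \qed

\medskip
Take a regular segment starting at $x\in U$. Let $b$ be a point on its
last link, or on the straight continuation of that link through a final
curved collision. The segments of the same cell whose last link is
aimed at $b$ form a \emph{fan}. We synchronize them by their distance
to $b$ and always continue the last link straight. Their Jacobi fields
vanish at $b$, so $|J|$ does not increase. There are no conjugate
points. Hence the fan is locally a graph $p=P(y)$, where $DP$ is
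negative definite and uniformly bounded.

We try to continue this graph along radii to the ball
$|y-y(x)|\le\eps$. Either we succeed, or the fan \emph{fails at time
$t$}: some limit of its members has its first singularity at time $t$.
If several fans are assigned to $x$, we allow limits of members of
different fans.

Let $E_r$ be the set of $(q,v)$ such that either
$\dist(q,\Gamma)\le r$, or $q$ is within $r$ of a curved wall and
$$
 |\la v,n\ra|\le\sqrt r+r/\ell(q).
$$
We measure classes of passages through $E_r$ by their
\emph{frequency}. If each passage keeps the particle in a set $E'$ for
a time $\vartheta(q)\le1$, the frequency is at most
$\int_{E'}d\mu/\vartheta$. Suppose a family of segments has bounded
overlap, meaning that boundedly many of them meet any unit time
interval of any trajectory. By Kac's formula, the $\nu$-measure of the
segments containing such a passage is at most a constant times the
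frequency.

\begin{lemma}\label{LmEnc}
{\rm(a)} Passages through $E_r$ have frequency $O(r)$.

{\rm(b)} For each $\eta>0$ there is a compact subset $S_\eta$ of the
smooth part of $S$ with the following property. For small $r$, all
passages except a class of frequency at most $\eta r$ are
\emph{simple}: the particle arrives along a free link of length at
least $h_\eta$ whose line is within $C_\eta r$ of $S_\eta$.

{\rm(c)} Suppose the fan through a trajectory $\gamma$ fails at time
$t$, along arcs whose length a fixed time before $t$ is at most $r$.
Then $\gamma$ passes through $E_{Cr}$ at the place of failure. If the
passage is simple, the limit trajectory arrives there along a singular
ray. The same holds for a family of parallel segments shifted by at
most $r$.
\end{lemma}

\noindent\emph{Proof}. (a) A passage within $r$ of $\Gamma$ keeps the
particle for a time $r$ in a set of measure $O(r^2)$. A passage of the
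second kind, at distance about $\ell\ge Cr$ from $\Gamma$, keeps it in
$E_{Cr}$ for a time of order $\min\{\sqrt r,\ell\}$, by (C1). The
corresponding part of $E_{Cr}$ has measure
$O(r\ell(\sqrt r+r/\ell))$. So these passages have frequency
$O(r\ell+r^2/\ell)$. Now sum over dyadic $\ell$.

(b) By the last bound, the passages of the second kind with
$Lr\le\ell\le1/L$ have frequency $O(r/L)$. We discard them, taking $L$
large. Among those with $\ell>1/L$ we discard the ones for which
$\la Kv,v\ra$ is very small. The rest of them are simple.

It remains to consider passages within $Lr$ of $\Gamma$. Off a set of
dimension at most $d-3$, the set $\Gamma$ is an analytic manifold that
bounds finitely many half-hypersurfaces. At such a point $z$, call $v$
generic if no image of $v$ under boundedly many reflections in their
tangent planes is tangent to one of these planes. The bound here is
that of (C2). We discard the pairs $(z,v)$ outside a large compact set
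of generic pairs. In the remaining passages all nearby collisions occur
within $C_\eta r$ of $z$. They are preceded by a free link of fixed
length, so these passages are simple.

(c) Suppose first that $\gamma$ has not made its final collision before
time $t$. Then $\gamma(t)$ is within $r$ of the singular point. If that
point is within $Cr$ of $\Gamma$, we are done. Otherwise the limit
trajectory is tangent to a wall. This wall is curved, because a line
lying in a flat wall would have met $\Gamma$ earlier. Parametrize the
arc by $s\in[0,r]$ so that $|J|\le1$. By \eqref{energy} and the
Cauchy--Schwarz inequality, there is $t'\in[t-r,t]$ with
$\int|J'(t',s)|\,ds\le C\sqrt r$. The quantity $|\la v,n\ra|$ is
continuous across collisions, and for the limit trajectory it is $O(r)$
at time $t'$. Hence it is $O(\sqrt r)$ for $\gamma$.

Suppose next that $\gamma$ makes its final collision before time $t$.
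If that collision were outside $E_{Cr}$, then all members of the arc
would hit the same wall transversally in a neighborhood free of other
walls. No failure could then occur at time $t$.

In a simple passage the limit trajectory has almost the same arrival
line as $\gamma$, by \eqref{energy}. After a transversal reflection it
cannot become singular within that passage. So the singularity lies on
its arrival link. For parallel families the argument is the same, and
it applies to both ends of the segment. \qed

\begin{lemma}[Tail bound]\label{LmTail}
Assign fans to the points of $U$; they may depend on $\eps$. Let
$B_\eps$ be the set of $x$ for which a fan of radius $\eps$ fails
before the $M$-th return to $U$. Then $\nu(B_\eps)\le CM\eps$, and
every weak limit of $\eps^{-1}\nu|_{B_\eps}$ as $\eps\to0$ vanishes on
$U\setminus\cS^+$.
\end{lemma}

\noindent\emph{Proof}. The first claim follows from
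Lemma~\ref{LmEnc}(a),(c). Near a compact set of points with regular
future, failures can occur only at late times. So it suffices to show
that the failures at times $t\ge T_0$ account for a measure at most
$\eta'\eps$, where $\eta'\to0$ as $T_0\to\infty$ and $\eps$ is small.
By Lemma~\ref{LmEnc}(b) we may consider only simple passages.

By Lemma~\ref{LmConormal}, almost every ray $z\in S_\eta$ has regular
past. Let $N_j(z)$ be the neutral space of its last $j$ units of time.
These spaces decrease to a space $N_\infty(z)$. Passages near a subset
of $S_\eta$ of small area have small frequency compared with $\eps$. We
may therefore restrict $z$ to finitely many compact sets, on each of
which $N_j=N_\infty$ for $j\ge j_0$, this space is continuous, and one
of the following two cases holds.

\textbf{Case 1}: $n_*\perp N_\infty(z)$. Normalize the fields of the
fan by $|J(0)|=1$. By \eqref{energy}, their energy during the $j_0$
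units of time before the passage is $O(1/T_0)$. So on the arrival link
$J'$ is small and $J$ is close to $N_\infty(z)$. Thus $\la n_*,J\ra$ is
small at the singular point. Since the arc reaches $S$, the arrival
line of $\gamma$ is within $\delta\eps$ of $S$, where $\delta$ is as
small as we like for large $T_0$ and small $\eps$. Such passages have
frequency at most $C_\eta\delta\eps$.

\textbf{Case 2}: $N_\infty(z)$ contains a direction transversal to $S$.
Let $k$ be its dimension. For almost every such $z$, the past segments
of length $j\ge j_0$ have nullity $k$. Otherwise, by analyticity, an
open piece of $S$ would lie in the thin set where $\dim N_j\ge k$. Its
shifts in a transversal neutral direction would fill an open subset of
this thin set, by Lemma~\ref{LmShift}, which is impossible.

Call collisions and visits \emph{events}. A \emph{piece} is a segment
between two events that is maximal subject to two conditions: its
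interior collisions have nullity at least $k$, and it contains at most
$M+1$ interior visits. Pieces are finite, by recurrence. They have
bounded overlap. Indeed, as a segment grows to the left of a given
link, its neutral space takes at most $d$ values. The left end of a
piece is determined by this value and by the number of visits on the
left. The same is true on the right.

For a cell $\mathfrak p$ of pieces of nullity $k$, consider the pairs
$(x,e)$ with $x\in\mathfrak p$ and $e$ a unit neutral vector. Give them
the product of $\nu$ and the uniform probability measure on the sphere.
Let $X_\delta(\mathfrak p)$ be the set of pairs for which the shift by
$se$ leaves $\mathfrak p$ for some $s\le\delta$. By
Lemma~\ref{LmEnc}(a),(c), we have
$\sum_{\mathfrak p}|X_\delta(\mathfrak p)|\le C_M\delta$. Fatou's lemma
gives
\beq\label{fatou}
 \sum_{\mathfrak p}\sigma_{\mathfrak p}<\infty,\qquad
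 \sigma_{\mathfrak p}=\liminf_{\delta\to0}|X_\delta(\mathfrak p)|/\delta .
\eeq
Let $X_\delta'\subset X_\delta$ consist of the pairs for which the
Jacobian of the shift stays above $1/2$ until the exit. Take
$\delta'\ll\delta$ and split $X'_\delta$ according to the interval of
length $\delta'$ in which the exit occurs. Each part can be shifted
into $X_{\delta'}$. Hence
$|X'_\delta|\le2(\delta/\delta'+1)|X_{\delta'}|$, and so
\beq\label{concave}
 |X'_\delta(\mathfrak p)|\le2\delta\,\sigma_{\mathfrak p}.
\eeq

Now fix a large $j$, and take $T_0>2j$ and $\eps$ small. A failure of
the present type lies in a piece of nullity $k$ and of length at least
$j$. For a fixed fraction of its neutral directions $e$, a shift by at
most $C\eps$ makes the arrival link singular. The Jacobian of this
shift is close to $1$, because the neutral space is smooth near our
compact set of rays. The constants do not depend on $j$. Each piece is
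responsible for the failures of at most $2M+2$ starting points. By
\eqref{concave}, these failures account for a measure at most
$C\eps\sum\sigma_{\mathfrak p}$. The sum runs over the cells that
contain pieces of length at least $j$. Each cell has bounded length, so
by \eqref{fatou} this sum tends to zero as $j\to\infty$. \qed

\subsection{Local ergodicity at curved collisions}

We prove the following statement by induction on $k\ge0$.

\medskip\noindent
$(*)_k$ \emph{The function $f$ is locally constant near every regular
segment of nullity at most $k$ that contains a curved collision.}
\medskip

It is enough to control horizontal derivatives, as the next lemma
shows. This is the second place where cylinders must be excluded.

\begin{lemma}\label{LmRot}
Suppose that near a transversal curved collision $f$ is independent of
$q$, both on the incoming and on the outgoing side. Then $f$ is locally
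constant there.
\end{lemma}

\noindent\emph{Proof}. Let $R_y$ be the reflection at a wall point $y$
near the collision point $y_0$. We have $f^-(v)=f^+(R_yv)$, where
$f^\mp$ are the incoming and outgoing values. The left side does not
depend on $y$. So $f^-$ is annihilated by the infinitesimal rotations
$R_y^{-1}dR_y$, which are multiples of $n\wedge dn$. It is then
annihilated by the Lie algebra $\mathfrak h$ that they generate. The
connected group of $\mathfrak h$ contains $R_yR_{y_0}$.

Let $E\ni n(y_0)$ be a maximal subspace with
$\mathfrak{so}(E)\subset\mathfrak h$. Since the wall is curved,
$\dim E\ge2$. The algebra $\mathfrak h$ also contains
$\mathfrak{so}(R_yE)$, because $R_yE=R_yR_{y_0}E$. As
$E\cap R_yE\ne0$, these two subalgebras generate
$\mathfrak{so}(E+R_yE)$. Thus $R_yE=E$, and so $n(y)\in E$ for $y$ near
$y_0$. The normals span $\IR^d$, so $\mathfrak h=\mathfrak{so}(d)$.
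\qed

\medskip
Fix $k$ and, if $k\ge1$, assume $(*)_{k-1}$. Let $O$ be the open set of
points lying on regular segments of nullity less than $k$ with a curved
collision. Then $f$ has a locally constant version on $O$. Fix a cell
of nullity $k$ with a curved collision, and call its segments
\emph{windows}. A window is \emph{generic} if $\dim N=k$ and, when
$k\ge1$, the conclusion of Lemma~\ref{LmRigid} holds there.

\begin{lemma}\label{LmGeneric}
Let $U$ be a small section placed on a link of a generic window. Then
the horizontal derivatives of $f$ vanish on $U$.
\end{lemma}

\noindent\emph{Proof}. For $x\in U$, let $\hat N(x)$ be the neutral
space of its window, projected to the disc along $v$. It depends
smoothly on $x$. Let $\omega>0$ be a small parameter and put
$T=\omega/\eps$. We proceed in four steps.

\medskip
1. \emph{Stable and unstable leaves}. Suppose $k\ge1$. Extend the
window of $x$ forward until its nullity drops. This happens at a curved
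collision, at some time $\tau(x)$. By Lemma~\ref{LmRigid} there are at
most $M$ returns to $U$ before that time. So $\tau$ is integrable, and
$\nu(\tau>T)=o(\eps)$.

The \emph{stable leaf} of $x$ is the fan aimed at the point at distance
$T$ beyond this final collision. It lies in $O$, so $f$ is constant on
it. On the neutral space its curvature operator is exactly the
reciprocal of the distance to the target. Define the \emph{unstable
leaf} in the same way in the past, with $1/\eps$ in place of $T$.

Suppose $k=0$. The energy of a field over a window is at least a fixed
multiple of $|J|^2$. By \eqref{energy}, a fan has shrunk by a factor
$C\theta^j$ after $j$ returns to $U$, where $\theta<1$. Assign to $x$
the fans aimed at a sequence of points going to infinity along its
trajectory. If they do not fail, a subsequence converges to a Lipschitz
graph, the stable leaf of $x$. Unstable leaves are defined in the same
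way. By Lemma~\ref{LmEnc}, failures after the $M$-th return account for
a measure $O(\theta^M\eps)$. So the conclusions of Lemma~\ref{LmTail}
hold for these leaves too.

For $k=0$ the trajectories in a leaf approach each other exponentially,
for almost every $x$. By Hopf's argument, $f$ is constant along the
leaves outside one null set. We use the absolute continuity theorem of
Katok and Strelcyn \cite{KS} in the following form: given a null set,
for almost every pair $(x,x')$ the intersection of the stable leaf of
$x$ and the unstable leaf of $x'$ avoids that set. The hypotheses of
\cite{KS} are power bounds for the measure of neighborhoods of the
singular set and for the first two derivatives near it. They follow
from the \L ojasiewicz inequality, since the collision map is
subanalytic once transparent walls are inserted to bound the free
flights.

In both cases, call $x$ \emph{bad} if its stable leaf of radius $r\eps$
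fails, or if $k\ge1$ and $\tau(x)>T$. Let $\lambda^s_r$ be a weak limit
of $\eps^{-1}\nu$ restricted to the bad points. Define $\lambda^u$
likewise for failures of unstable leaves of radius $C_1\eps$, with
$C_1$ a large constant. We take all limits along one sequence
$\eps\to0$. By Lemma~\ref{LmTail}, on $U$,
\beq\label{lambda}
 \lambda^s_r(U)\le Cr,\qquad
 \lambda^s_r\ \text{is carried by }\cS^+,\qquad
 \lambda^u\ \text{is carried by }\cS^- ,
\eeq
where $C$ does not depend on $\omega$.

\medskip
2. \emph{Joining nearby points}. Write the leaves as graphs $P^s$ and
$P^u$. Let $H(x)$ be a smooth field of symmetric matrices on an open
part of $U$, with $H\hat N=0$. Suppose that $\|H-DP^u\|\le h$ for the
unstable leaves there, where $h$ is at most a fixed constant. For a
unit vector $a$ put $V=(a,Ha)$. We claim that on this open part $Vf$ is
a measure and
\beq\label{key}
 |Vf|\le\lambda^u+\lambda^s_r,\qquad r=C(h+\omega).
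\eeq

Let $x=(y_0,p_0)$ and $x'=x+\eps V(x)$. Suppose that $x$ is not bad and
that the unstable leaf of $x'$ does not fail. We look for a zero of
$g=P^u-P^s$, formed from these two leaves. Split vectors as
$\delta=\delta_\perp+\delta_N$ with respect to $\hat N(x)$.

We have $|g(y_0)|\le(h+o(1))\eps$. Also $|g(y_0)_N|\le C\eps^2$, since
$H$ annihilates $\hat N(x)$, the matrix $DP^u$ is $O(\eps)$ on
$\hat N$, and $\hat N$ is Lipschitz. On a neighborhood of size
$O(\eps)$ the symmetric matrix $G=Dg$ satisfies
$$
 \la G\delta_\perp,\delta_\perp\ra\ge c|\delta_\perp|^2,\qquad
 \la G\delta_N,\delta_N\ra\ge\frac cT|\delta_N|^2,\qquad
 |G\delta_N|\le\frac CT|\delta_N|.
$$
The first inequality comes from the energy of the window. The second
uses $\tau\le T$. In the third, the rotation of $\hat N$ contributes
$O(\eps)$, which is at most $1/T$ if $\omega$ is small.

Consider the product of balls $|\delta_\perp|\le r_1$,
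$|\delta_N|\le r_2$, where $\delta=y-y_0$. On its two faces,
respectively,
\begin{align*}
 \la g,\delta_\perp\ra&\ge r_1\big(cr_1-Cr_2/T-(h+o(1))\eps\big),\\
 \la g,\delta_N\ra&\ge r_2\big(cr_2/T-Cr_1/T-C\eps^2\big).
\end{align*}
Both are positive for small $\eps$ if $r_1=C'(h+\omega)\eps$ and
$r_2=C'r_1$, with $C'$ large. By Brouwer's theorem $g$ has a zero in
the product. So the leaves meet, and $f(x)=f(x')$.

For $k=0$ there is no component $\delta_N$, and the equality holds for
almost every pair $(x,x')$. In that case we first replace $V$ by $V+e$
for a generic small constant vector $e$, and let $e\to0$ afterwards.
Dividing $|f(x+\eps V)-f(x)|$ by $\eps$ and passing to the limit gives
\eqref{key}.

\medskip
3. \emph{Reduction to the singular set}. Take $H=0$. By \eqref{lambda}
and \eqref{key}, every horizontal derivative of $f$ is a measure
carried by $\cS^+\cup\cS^-$.

We recall some facts on functions of bounded variation along a vector
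field $V$. The measure $Vf$ does not charge sets of zero area. On a
hypersurface transversal to $V$, the function $f$ has one-sided traces,
and these do not depend on $V$. The restriction of $Vf$ to a
hypersurface is the jump of $f$, times the normal component of $V$,
times area. By Lemma~\ref{LmConormal} and time reversal, it remains to
show that $f$ does not jump across $\cS^+$.

\medskip
4. \emph{Crossing $\cS^+$}. Let $Z$ be a compact subset of one of the
hypersurfaces forming $\cS^+$, disjoint from $\cS^-$ and from $O$. All
past extensions of the window of a point $x_1\in Z$ are regular and
have nullity $k$.

Fix a large $j$. For $x$ near $x_1$, let $H(x)$ be the slope at $x$ of
the wave front that was flat $j$ units of time earlier. Then $H\ge0$
and $H\hat N=0$. The unstable leaves near $x_1$ extend beyond time
$-j$. Their curvature operators lie between those of the flat front and
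of the point source at time $-j$. These two differ by at most $1/j$, as
one sees by multiplying a Jacobi field of the flat front by a linear
cutoff and comparing energies. So we may take $h=C/j$.

Choose $a$ parallel to the component $\zeta$ of the conormal at $x_1$.
By Lemma~\ref{LmConormal}, the pairing of the conormal with $V$ is
proportional to $\la(\cU+H)\zeta,\zeta\ra$. It is bounded below near
$x_1$, uniformly on $Z$ and in $j$. Partition $Z$ into finitely many
Borel sets lying in such neighborhoods, and apply \eqref{key} to each.
Since $\lambda^u(Z)=0$, we get
$$
 \int_Z|\text{jump of }f|\le C\lambda^s_r(U)\le C(1/j+\omega).
$$
Let $j\to\infty$ and $\omega\to0$. Thus $f$ has no jump on $Z$, and it
has none in $O$ either. \qed

\medskip
Apply Lemma~\ref{LmGeneric} on both sides of a curved collision. By
Lemma~\ref{LmRot}, $f$ is locally constant near every generic window.
The remaining windows form a thin set, across which $f$ might still
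jump.

\begin{lemma}\label{LmThin}
The horizontal derivatives of $f$ vanish near every window.
\end{lemma}

\noindent\emph{Proof}. Otherwise $f$ takes different constant values on
the two sides of a smooth hypersurface $\Sigma$ whose conormal has
$\xi\ne0$. Moving the section along the link changes $\la\xi,\zeta\ra$
at a nonzero rate. Reversing time if necessary, we may thus assume that
$\la\xi,\zeta\ra<0$. Choose $U$ so small that the conormal is almost
constant and $f$ is locally constant off $\Sigma$ in a neighborhood of
$\overline U$.

By Lemma~\ref{LmConormal}, $\Sigma\cap\cS^+$ has zero area. Pick a
compact set $Z\subset\Sigma\cap U\setminus\cS^+$ of positive area. The
points within $c\eps$ of $Z$ form a set of measure at least $c'\eps$.

Fix $m$. To each such point $x$ assign the fan aimed at the position of
its $m$-th return to $U$. By Lemma~\ref{LmTail}, the fans of radius
$\eps$ fail only on a subset of measure $o(\eps)$. Since $DP\le0$ and
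$\la\xi,\zeta\ra<0$, the curve of the fan lying over the direction
$\zeta$ crosses $\Sigma$. So $f$ is not constant along this curve.

The image of the curve at the $m$-th return consists of rays through
one point. The return takes a time at least $c''m$, so convexity of
$|J|$ shows that the image has diameter at most $C\eps/m$. It must meet
$\Sigma$, since $f$ is not constant on it. Thus the $m$-th return map,
which preserves $\nu$, sends a set of measure $(c'-o(1))\eps$ into a
set of measure at most $C\eps/m$. This is impossible for large $m$.
\qed

\medskip
Lemmas~\ref{LmThin} and~\ref{LmRot} give $(*)_k$, and the induction is
complete. Now apply $(*)_{d-1}$ to segments consisting of a single
collision. The transversal collisions with a given wall form a
connected set. Hence
\beq\label{const}
 f\ \text{equals a constant }\bar f_i\text{ on the collisions with each
 curved wall }W_i .
\eeq

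\subsection{The flat walls}

We discard the transparent discs. It remains to pass from
\eqref{const} to the whole phase space.

\begin{lemma}\label{LmFlat}
An invariant function $f$ satisfying \eqref{const} is constant.
\end{lemma}

\noindent\emph{Proof}. Glue two copies of $Q\setminus\Gamma$ along the
flat walls. Behind each curved wall attach a collar of thickness
$c\,\ell(y)$. The result is a flat manifold $\cR$. Extend $f$ to the
collars by the constants $\bar f_i$. By \eqref{const}, the extended
function is constant along almost every \emph{straight} line in $\cR$.

Lift $f$ to the bundle of orthonormal pairs $(q,v,w)$. Put
$X=\la v,\nabla_q\ra$ and $Y=\la w,\nabla_q\ra$. These fields commute,
and $Xf=0$. Let $u_j$ denote the Fourier modes of a function $u$ under
rotation of the pair $(v,w)$ in its plane. The operators
$\eta_\pm=(X\mp iY)/2$ shift the modes by $\pm1$.

Integration by parts gives
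$$
 e_j(u,z):=\la\eta_+u_j,\eta_+z_j\ra=\la\eta_-u_j,\eta_-z_j\ra .
$$
There are no boundary terms in the cases used below. Indeed, near each
boundary point either one of the functions is zero or constant, or both
depend on $q$ only. Fix $m$, and let $\Pi$ be the projection onto the
modes $j>m$. It acts at each fixed $q$. Since $X=\eta_++\eta_-$ and
$-iY=\eta_+-\eta_-$, summation over $j>m$ telescopes to
\beq\label{pestov}
 2(e_m+e_{m+1})(u,z)=\la\Pi Xu,-iYz\ra+\la-iYu,\Pi Xz\ra .
\eeq

Let $S_\eps$ be a smooth radial convolution in $q$ at scale $\eps$,
with the frame kept parallel. We use it at distance at least $C\eps$
from $\Gamma$ and at depth at most $10\eps$ in the collars. There it
commutes with $X$, $Y$ and $\Pi$. Approximating $f$ in $L^2$ by smooth
functions shows that $\|YS_\eps f\|=o(1/\eps)$. Let $\psi_\Gamma$ be a
cutoff at scale $\eps$ that vanishes within $C\eps$ of $\Gamma$.

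\medskip
1. \emph{Each mode has a gradient}. Take $u=z=\psi_\Gamma S_\eps f$ in
\eqref{pestov}. The function $Xu$ is supported over a set of volume
$O(\eps^2)$, where both $Xu$ and $Yu$ are $O(1/\eps)$. So $e_m(u,u)$ is
bounded. Letting $\eps\to0$, we get $\eta_\pm f_m\in L^2$ for every
$m$.

\medskip
2. \emph{A test function}. Fix $s>0$ and put $T=s/\eps$. Cut each
billiard trajectory at its curved collisions. For a phase point $x$,
let $t(x)$ be the time distance from $x$ to $E_{C_2\eps}$ within its
own part of the trajectory, where $C_2$ is large. Put
$g=f\min\{1,t/T\}$. Continue $g$ as a constant along the lines that
enter or leave a collar through a collision outside $E_{C_2\eps}$. Set
$g=0$ elsewhere in the collars.

By Lemma~\ref{LmEnc}(a), the set where $t<T$ has measure $O(s)$, once
$\eps$ is small. Hence
\beq\label{gbounds}
 \|g-f\|\le C\sqrt s,\qquad \|Xg\|\le C\sqrt s/T=C\eps/\sqrt s .
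\eeq
By the same lemma, the curved collisions at which $g\ne\bar f_i$ have
$\nu$-measure $O(\eps)$.

The function $z=S_\eps g$ vanishes near $\Gamma$, and
$u=S_\eps f$ is constant at depth greater than $\eps$. Apply
\eqref{pestov} to this pair. Since $Xu=0$,
\beq\label{small}
 |(e_m+e_{m+1})(u,z)|\le\|Yu\|\,\|Xz\|\to0
 \qquad(\eps\to0,\ s\text{ fixed}).
\eeq

\medskip
3. \emph{The modes of $z$ have bounded gradients}. Let $\psi$ be a
function of the depth that equals $1$ up to depth $2\eps$ and $0$
beyond depth $3\eps$. Put
$$
 \tilde z=\psi z+(1-\psi)\psi_\Gamma\bar f_i .
$$
We apply \eqref{pestov} to $(\tilde z,\tilde z)$ and estimate the three
parts of $X\tilde z$.

The part $\psi Xz$ contributes at most
$$
 \|Xz\|\,\|Y\tilde z\|\le
 \frac{C\eps}{\sqrt s}\Big(\frac{C\sqrt s+o(1)}{\eps}\Big)=C+o(1),
$$
by \eqref{gbounds}. The cutoff terms within $O(\eps)$ of $\Gamma$
contribute $O(1)$, as in Step~1.

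The last part is $(X\psi)(z-\bar f_i)$, supported in a layer of
thickness $\eps$. Let $\kappa(q,v)$ be the average, over the
$\eps$-ball about $q$, of the indicator of $\{g\ne\bar f_i\}$. On the
layer this part is at most $C|\la v,n\ra|\kappa/\eps$, and
$|Y\tilde z|\le C\kappa/\eps$. We use the following inequality on a
circle. If $0\le\kappa\le1$, $|\phi_1|\le|\cos\theta|\,\kappa$ and
$|\phi_2|\le\kappa$, then
\beq\label{circle}
 |\la\Pi\phi_1,\phi_2\ra|\le C\int|\cos\theta|\,\kappa\,d\theta .
\eeq
To prove it, split the circle into the bands where
$|\cos\theta|\approx2^{-i}$. Let $\kappa_i\le C2^{-i}$ be the integral
of $\kappa$ over the $i$-th band. Equal or adjacent bands are handled
by the $L^2$ bound for $\Pi$. For the other pairs, the kernel of $\Pi$
is $O(1/|\theta-\theta'|)$. So the pair $(i,j)$ contributes at most
$C2^{-i}\kappa_i\kappa_j/\max\{2^{-i},2^{-j}\}$. The sum of these terms
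is at most $C\sum2^{-i}\kappa_i$, which proves \eqref{circle}.

By \eqref{circle}, the last part contributes at most
$C\eps^{-2}\int|\la v,n\ra|\kappa$, integrated over the layer. A line
crossing the wall outside $E_{C_2\eps}$ spends a time
$O(\eps/|\la v,n\ra|)$ in the layer. Such lines with $g\ne\bar f_i$
therefore add $O(\eps^2)$ to the integral. All other lines have
$|\la v,n\ra|\le C(\sqrt\eps+\eps/\ell)$, and they also add
$O(\eps^2)$. Altogether,
$$
 \limsup_{\eps\to0}e_m(\tilde z,\tilde z)\le C,
$$
with $C$ independent of $s$.

\medskip
4. \emph{Passing to the limit}. Let $s\to0$ slowly as $\eps\to0$. Then
$\tilde z\to f$ in $L^2$, so by Step~3 we have
$\eta_+\tilde z_m\to\eta_+f_m$ weakly. By Step~1,
$\eta_+u_m\to\eta_+f_m$ strongly. Moreover $\tilde z=z$ wherever $u$
has nonzero gradient. So \eqref{small} gives
$\|\eta_+f_m\|^2+\|\eta_+f_{m+1}\|^2=0$. The same argument applies to
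$\eta_-$. As $m$ is arbitrary, $Yf=0$.

Thus $f$ is locally independent of $q$ on $\cR$. Every component of
$\cR$ contains a collar, where $f$ is constant in $v$ as well. Hence
$f$ is constant. \qed

\medskip
Lemma~\ref{LmFlat} and \eqref{const} prove ergodicity. In particular,
almost every trajectory has curved collisions.

Suppose that on a set of positive measure the nullities of long
segments stayed positive. They would then stabilize at some $k\ge1$.
Almost every such trajectory would contain a generic window of nullity
$k$. By Poincar\'e recurrence it would pass near that window infinitely
often, contrary to Lemma~\ref{LmRigid}. So almost every trajectory
contains a sufficient window, and returns near it with positive
frequency. The contraction found in Step~1 of the proof of
Lemma~\ref{LmGeneric}, applied in both directions of time, shows that
all transversal Lyapunov exponents are nonzero. This completes the
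proof of Theorem~\ref{TmMain}. \qed

\end{document}
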